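# Nilpotency class under a polynomial identity, and a counterexample to Higman's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moens proved that a finite group with a fixed-point-free automorphism satisfying a good identity of degree $d$ is nilpotent of class at most $d^{2^d}$, away from finitely many primes. We lower this bound to $2^d-1$ when the identity has no cyclotomic factor. When the identity is also irreducible, we lower it to $\max\{29,\sqrt{4d+1}\}$, which has the optimal order of growth. We also construct examples of superpolynomial class. They show that Higman's conjecture on fixed-point-free automorphisms of prime order $p$ is false for every $p\ge 11$.

## 1. Introduction

### Definitions

A polynomial $r\in\mathbb Z[t]$ is an *identity* of an endomorphism $\alpha$ of a group $G$ if it can be written as $\sum_{j=1}^l n_jt^{m_j}$, with repeated exponents allowed, so that
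$$\alpha^{m_1}(x)^{n_1}\cdots\alpha^{m_l}(x)^{n_l}=1\qquad\text{for all }x\in G.$$
Throughout, $r$ has degree $d\ge1$, leading coefficient $a$ and set of roots $X$, and $r(0)\neq0$.

The polynomial $r$ is *good* if $r(1)\ne0$ and $r$ has no nonconstant divisor in $\mathbb Q[t^u]$ for any $u\ge2$. The set $X$ is *arithmetically free* if there are no $\lambda,\mu\in X$ with $\lambda\mu^k\in X$ for all $k\ge0$. This holds when $r$ is good [M2], and also when $X$ contains no root of unity.

Put
$$\Delta=a\prod_{\substack{\lambda,\mu\in X\\ \lambda\ne\mu}}a(\lambda-\mu)\prod_{\substack{\lambda,\mu,\nu\in X\\ \lambda\mu\notin X}}a^2(\lambda\mu-\nu).$$
Both products are Galois-invariant algebraic integers, so $\Delta$ is a nonzero integer multiple of $a$. Every prime dividing $\Delta$ divides the invariant $\operatorname{Discr}_*(r)\operatorname{Prod}(r)$ of [M2], which is built from the same factors. A group has *no $\Delta$-torsion* if $g^\Delta=1$ implies $g=1$. We write $c(G)$ for the nilpotency class.

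### Previous results

Let $h(p)$ be Higman's function: the largest class of a Lie ring, or of a nilpotent group, with a fixed-point-free automorphism of prime order $p$. Higman [H] proved that $h(p)$ is finite and that $h(p)\ge(p^2-1)/4$ for odd $p$. Kreknin and Kostrikin [KK] gave a doubly exponential upper bound. *Higman's conjecture* states that $h(p)=(p^2-1)/4$ for odd $p$. It holds for $p=3,5,7$, the last case being due to Scimemi (see [Shu]). It is recorded as open for $p\ge11$ in [M2].

Moens's main theorem [M2, Theorem 1.2.8] concerns a finite group $G$ with a fixed-point-free automorphism having a good identity $r$. It gives
$$G=B\rtimes(C\times D),\qquad c(D)\le d^{2^d}.\tag{1}$$
Here $B$ is a normal Hall subgroup for the primes dividing an explicit nonzero integer $\operatorname{Cong}(r)$. The group $C\times D$ is nilpotent, and $D$ is its Hall subgroup for the primes not dividing $\operatorname{Discr}_*(r)\operatorname{Prod}(r)$.

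The recent paper of Burde and Moens has the bound $|X|^{2^{|X|}}$ for arithmetically free $X$ [BM, Theorem 1.2.4], and $d^{2^d}$ for irreducible $r$ [BM, Corollary 1.0.1]. For the underlying graded Lie algebras, [M1, Corollary 3.9] gives $|X|^{2^{|X|-1}-1}$. These are the best bounds in terms of the degree that I know of. The introduction of [BM] also announces refinements (Corollary 8.1.4, and Remark 8.1.5 for almost all polynomials), whose statements I have not seen. The related work [KM] bounds the Fitting height rather than the class.

### New results

In Theorems A and B, $G$ is a nilpotent group with no $\Delta$-torsion that has an endomorphism with identity $r$.

**Theorem A.** *Suppose that $r$ is irreducible over $\mathbb Q$ and its roots are not roots of unity. Then*
$$c(G)\le\max\{29,\sqrt{4d+1}\}\qquad\text{and}\qquad c(G)\le (d+1)/2.$$
*If moreover $X=X^{-1}$, then $c(G)\le\max\{29,\sqrt{2d+1}\}$.*

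**Theorem B.** *Let $d_1,\dots,d_m$ be the degrees of the distinct non-cyclotomic irreducible factors of $r$ over $\mathbb Q$, and put $P=\prod_i(1+d_i)$. If $r$ has no cyclotomic factor, then*
$$c(G)\le P-1\le 2^d-1.$$
*More generally, if $X$ is arithmetically free and contains exactly $e$ roots of unity, then $c(G)<(1+e^s)P^s$, where $s=2^e$.*

The group $D$ in (1) is isomorphic to a characteristic section of $G$, so it inherits the identity. Hence **these bounds replace $d^{2^d}$ in (1), with no further primes excluded.**

The next theorem gives lower bounds. In each part, "there are examples" means that for every sufficiently large prime $q$ there is a finite $q$-group with a fixed-point-free automorphism of the stated kind.

**Theorem C.**

1. *For every prime $p\ge11$ there are examples with an automorphism of order $p$ and class at least*
$$\max\Big\{\tfrac12(p-1)(p-3),\ 2^{\sqrt{2p}-1}\Big\}>\frac{p^2-1}{4}.$$
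*So Higman's conjecture is false for every prime $p\ge11$. For instance, $h(11)\ge40$.*
2. *For every $d\ge4$ there is a good $r$ of degree $d$, without cyclotomic factors, for which there are examples with identity $r$ and class greater than $2^{\sqrt{2d}-2}$.*
3. *Let $\Phi$ be an irreducible simply laced root system with Coxeter number $\kappa$. There is a good, irreducible, non-cyclotomic $r$ of degree $|\Phi|$, with $X=X^{-1}$, for which there are examples with identity $r$ and class $\kappa-1$.*

In part 3, type $D_n$ gives $d=2n(n-1)$ and class $2n-3=\sqrt{2d+1}-2$. So for infinitely many $d$, Theorem A is sharp up to a factor tending to $\sqrt2$, and its last bound is sharp up to an additive $2$. Type $E_8$ gives $d=240$ and class $29$, which attains that last bound. Parts 1 and 2 show that, if either hypothesis on $r$ in Theorem A is dropped, no polynomial bound holds.

I do not improve the doubly exponential upper bound on $h(p)$. When all roots of $r$ are roots of unity, Theorem B only returns the known bound.

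## 2. Reduction to graded Lie rings

The *support* of a graded Lie ring is the set of degrees of its nonzero components. The following reduction is essentially that of [H] and [M2].

**Lemma 1.** *Let $G\neq1$ be as in Theorems A and B. There is a Lie ring $L$ of class $c(G)$, graded by $\overline{\mathbb Q}^\times$, with support in $X$.*

*Proof.* The ring $R=\mathbb Z[1/\Delta][X]$ is a finitely generated torsion-free module over $\mathbb Z[1/\Delta]$, hence a free one. All the factors defining $\Delta$ are units of $R$.

Let $M$ be the Lie ring of the lower central series of $G$, and put $L=M\otimes R$. The last nonzero component of $M$ is a subgroup of $G$. It has no $\Delta$-torsion, so it embeds in $L$. Thus $c(L)=c(G)$.

The induced endomorphism $\alpha$ of $L$ satisfies $r(\alpha)=0$. The polynomials $t-\lambda$, for $\lambda\in X$, are pairwise comaximal in $R[t]$. Hence $L=\bigoplus_{\lambda\in X}L_\lambda$, where $\alpha-\lambda$ is nilpotent on $L_\lambda$.

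The operator $\alpha\otimes\alpha-\lambda\mu$ is nilpotent on $L_\lambda\otimes_RL_\mu$. So a power of $\alpha-\lambda\mu$ kills $[L_\lambda,L_\mu]$. But $\alpha-\lambda\mu$ is invertible on $L_\nu$ whenever $\nu\ne\lambda\mu$, because $\nu-\lambda\mu$ is a unit. Therefore $[L_\lambda,L_\mu]\subseteq L_{\lambda\mu}$, where $L_{\lambda\mu}=0$ if $\lambda\mu\notin X$. ∎

We now make the grading Euclidean. Let $\langle X\rangle$ be the multiplicative group generated by $X$. Put $E=\langle X\rangle\otimes_{\mathbb Z}\mathbb R$, written additively. The kernel of $\langle X\rangle\to E$ consists of the roots of unity in $\langle X\rangle$.

The Galois group of $r$ acts on $E$, and we choose an invariant inner product. Then $L$ is graded by $E$, with support in the image $Y$ of $X$. **Conjugate roots have images of equal length.**

## 3. Proof of Theorem B

The next argument is modelled on Dlab and Ringel's bound for the Loewy length of a quasi-hereditary algebra [DR].

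**Proposition 2.** *Let $L$ be a Lie ring graded by a Euclidean space. Suppose its support lies in a finite set $Y=Y_1\sqcup\dots\sqcup Y_k$, where each $Y_i$ consists of vectors of one length. For $y\in Y$, let $\nu(y)\ge1$ be such that every product of $\nu(y)$ operators from $\operatorname{ad}L_0$ kills $L_y$. Then $L$ is nilpotent, and*
$$c(L)<\prod_{i=1}^k(1+w_i),\qquad\text{where } w_i=\sum_{y\in Y_i}\nu(y).$$

*Proof.* Number the $Y_i$ so that the lengths are non-increasing. Let $\pi_y$ be the projection of $L$ onto $L_y$. Let $J$ be the additive span of the operators
$$(\operatorname{ad}x_n)\cdots(\operatorname{ad}x_1)\pi_y\qquad(n\ge1,\ y\in Y,\ x_j\text{ homogeneous}).\tag{2}$$
This is an ideal of the unital ring $\mathcal A=J+\sum_y\mathbb Z\pi_y$, and it contains $\operatorname{ad}L$. Let $I_i$ be the ideal of $\mathcal A$ generated by the $\pi_y$ with $y\in Y_1\cup\dots\cup Y_i$. Thus $I_0=0$ and $I_k=\mathcal A$.

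We first show that
$$(\pi_yJ\pi_y)^{\nu(y)}\subseteq I_{i-1}\qquad\text{for }y\in Y_i.\tag{3}$$
The group $\pi_yJ\pi_y$ is spanned by the products (2) of total degree $0$. Call a degree $b$ *outward* if $b\ne0$ and $\langle y,b\rangle\ge0$.

Interchanging two adjacent operators $\operatorname{ad}x_j$ changes (2) by a shorter product of the same form and total degree. By induction on the length, $\pi_yJ\pi_y$ is therefore spanned by products in which all factors of outward degree act first. There are two cases.

- Some factor has outward degree. Then the degree $b$ of $x_1$ is outward, so $|y+b|>|y|$. Either $(\operatorname{ad}x_1)\pi_y=0$, or $y+b\in Y_j$ for some $j<i$. So the product lies in $I_{i-1}$.
- No factor has outward degree. Then each degree $b$ is zero or satisfies $\langle y,b\rangle<0$. The degrees sum to zero, so they are all zero.

Modulo $I_{i-1}$, then, $\pi_yJ\pi_y$ is spanned by products (2) with all $x_j\in L_0$. This proves (3).

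Next we show that
$$(I_iJ)^{w_i}I_i\subseteq I_{i-1}.\tag{4}$$
Modulo $I_{i-1}$, the left side is spanned by the sets
$$\mathcal A\,\pi_{y_0}J\pi_{y_1}J\cdots J\pi_{y_{w_i}}\mathcal A\qquad(y_0,\dots,y_{w_i}\in Y_i).$$
Some $y$ occurs at least $\nu(y)+1$ times among the $y_j$, so (3) gives (4).

By (4), the inclusion $J^{N-1}\subseteq I_i$ implies $J^{(1+w_i)N-1}\subseteq I_{i-1}$. Starting from $J^0=\mathcal A=I_k$, we obtain $J^{N-1}=0$ for $N=\prod_i(1+w_i)$. Hence all commutators of length $N$ vanish. ∎

Taking the $Y_i$ to be single points gives the following.

**Corollary 3.** *Let $L$ be graded by a torsion-free abelian group, with $L_0=0$ and at most $d$ nonzero components. Then $c(L)\le2^d-1$.*

**Proof of Theorem B.** Take $L$ and $Y$ from Section 2, and partition $Y$ into Galois orbits.

If $r$ has no cyclotomic factor, then $L_0=0$ and we may take $\nu=1$. Every orbit is the image of the root set of an irreducible factor. Proposition 2 gives $c(L)<P$. Also $P\le2^d$, since $1+d_i\le2^{d_i}$.

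In general, the component $L_0$ of Euclidean degree zero is the sum of the $L_\zeta$ over the $e$ roots of unity $\zeta\in X$. None of these is $1$, by arithmetic freeness. We use the theorem of Kreknin and Shalev ([Sha, Proposition 2.4]; see [BM, Theorem 2.0.11]):

> A Lie ring graded by the multiplicative group of a field, with support in a set of $e$ elements other than $1$, has derived length at most $2^e$.

Thus $L_0$ has derived length at most $s$.

Fix $y\in Y$, and let $n=n_y$ be the number of roots with image $y$. We show that $\nu(y)=n^s$ is admissible, by the argument of [KK] and [M1]. Here we use the finer grading by $\overline{\mathbb Q}^\times$. Let $H$ be a graded subring of $L_0$ with derived subring $H'$, and let $W\subseteq L_y$ be a graded $H$-submodule. Write $H^jW$ for the result of applying $\operatorname{ad}H$ to $W$ $j$ times. We claim that
$$H^nW\subseteq H'W.\tag{5}$$

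On $W/H'W$ the elements of $H$ commute. Suppose that homogeneous elements of degrees $\zeta_1,\dots,\zeta_n$ have a nonzero product on a vector of degree $\lambda$ in this quotient. Then every subproduct is nonzero on that vector. So the sets
$$S_0=\{\lambda\},\qquad S_j=S_{j-1}\cup\zeta_jS_{j-1}$$
consist of roots with image $y$. An equality $S_j=S_{j-1}$ would give $\lambda\zeta_j^k\in X$ for all $k\geq 0$, contrary to arithmetic freeness. Hence $|S_n|>n$, a contradiction. This proves (5).

Iterating (5) gives $H^{nj}W\subseteq(H')^jW$. Descending the derived series of $L_0$, we get $L_0^{\,n^s}L_y=0$, as required.

If $e>0$, the orbit $\{0\}$ contributes the factor $1+e^s$ in Proposition 2. The preimage in $X$ of any other orbit is the root set of a collection of non-cyclotomic irreducible factors, with degrees $d_j$, $j\in K$, say. That orbit contributes
$$1+\sum_y n_y^s\le\Big(1+\sum_{j\in K}d_j\Big)^s\le\prod_{j\in K}(1+d_j)^s.$$
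Multiplying these contributions proves the theorem. ∎

## 4. Proof of Theorem A

Under the hypotheses of Theorem A, the set $Y$ is a single orbit of nonzero vectors. Rescale so that they have squared length $2$. We have $|Y|\le d$, and $Y=-Y$ if $X=X^{-1}$. So Theorem A follows from Lemma 1 and the next proposition.

**Proposition 4.** *Let $L$ be a Lie ring graded by a Euclidean space, with support in a finite set $Y$ of vectors of squared length $2$. Suppose $L$ has a nonzero commutator of length $n$. Then $2n-1\le|Y|$. Moreover, either $n\le29$ or $n^2-1\le2\,|Y\cup-Y|$.*

*Proof.* We may assume $n\ge2$. We will show that the degrees in a nonzero commutator lie in a root system, and that many roots of this system must lie in $Y$.

**Step 1: an invariant form.** We use the standard coadjoint extension. Let $L^*=\bigoplus_y\operatorname{Hom}(L_y,\mathbb Q/\mathbb Z)$, where the summand indexed by $y$ has degree $-y$. Let $L$ act by $(xf)(z)=-f([x,z])$, and form $T=L\ltimes L^*$ with $L^*$ abelian. The support of $T$ lies in $Y\cup-Y$. The symmetric form
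$$B(x+f,\,x'+f')=f(x')+f'(x)$$
satisfies $B([u,v],w)=B(u,[v,w])$. Also $B(T_y,T_z)=0$ unless $y+z=0$.

Call a finite family $(x_i)$ of homogeneous elements of $T$ *live* if $B(u,v)\ne0$ for some Lie monomials $u,v$ that together involve each $x_i$ exactly once. The degrees $a_i$ of a live family have squared length $2$ and sum to zero.

**Step 2: merging.** *Let $i\ne j$ be indices in a live family with at least three members. Then $\langle a_i,a_j\rangle$ is an integer $\ge-1$. If it equals $-1$, replacing $x_i,x_j$ by $[x_i,x_j]$ gives a live family.*

By invariance, $B(u,v)=\pm B(x_j,u')$ for a monomial $u'$ in the other members. By the Jacobi identity, $u'$ is an integer combination of monomials obtained by applying operators $\operatorname{ad}x_k$ to $x_i$. So there is a nonzero expression
$$B\big(x_j,\ (\operatorname{ad}u_\ell)\cdots(\operatorname{ad}u_1)x_i\big),\tag{6}$$
in which $u_1,\dots,u_\ell$ are Lie monomials that together involve each remaining member once. Choose one with $\ell$ minimal. Necessarily $\ell\ge1$.

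Interchanging adjacent $u$'s changes (6) by an expression with $\ell-1$ factors, which is zero by minimality. So (6) is nonzero for every order of the $u$'s.

Let $b_k$ be the degree of $u_k$. It follows that $b_k$, $a_i+b_k$ and $a_i+b_k+b_l$ (for $k\ne l$) all lie in the support of $T$, and so have squared length $2$. Hence $\langle a_i,b_k\rangle=-1$ for each $k$. Since $a_j=-a_i-\sum_kb_k$, we get
$$\langle a_i,a_j\rangle=\ell-2.$$
If this is $-1$, then $\ell=1$ and (6) equals $\pm B([x_i,x_j],u_1)$. This proves Step 2.

**Step 3: subsums.** Write $a_S=\sum_{i\in S}a_i$. *Let $S$ be a nonempty proper set of indices of a live family, with $|a_S|^2\le2$. Then some Lie monomial involving each $x_i$, $i\in S$, exactly once is nonzero. In particular $|a_S|^2=2$.*

This is clear if $|S|=1$. If $|S|\ge2$, the family has at least three members and $|a_S|^2<2|S|$. So two indices in $S$ have negative inner product. Merge them by Step 2 and use induction on $|S|$.

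Now fix homogeneous $x_1,\dots,x_n\in L$ whose left-normed commutator is nonzero. Choose a homogeneous $x_0\in L^*$ that does not vanish on it. The family $x_0,\dots,x_n$ is live, so its degrees satisfy:

- **(i)** all $\langle a_i,a_j\rangle$ are integers;
- **(ii)** $a_0+\dots+a_n=0$, and no nonempty proper subsum is zero;
- **(iii)** if $S\subseteq\{1,\dots,n\}$ and $|a_S|^2=2$, then $a_S\in Y$.

By (i), the vectors of squared length $2$ in the lattice generated by the $a_i$ form a simply laced root system $\Phi$. The $a_i$ lying in any one irreducible component sum to zero, because distinct components are orthogonal. By (ii) they all lie in one component. They span, so $\Phi$ is irreducible, of type $A$, $D$ or $E$.

**Step 4: counting splittings.** Put $v_k=a_1+\dots+a_k$. This lies in $Y$ for $1\le k\le n$. A *splitting* of $v_k$ is an unordered pair of vectors $\{a_S,a_{S'}\}\subseteq\Phi$ with $S\sqcup S'=\{1,\dots,k\}$. We show by induction that $v_k$ has at least $k-1$ splittings.

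Let $k\ge2$, and let $\sigma$ be the reflection in $a_k$. Since $v_{k-1},a_k,v_k\in\Phi$, we have $\langle v_{k-1},a_k\rangle=-1$.

Let $\{\beta,\beta'\}$ be a splitting of $v_{k-1}$. By (ii), neither member is $-a_k$. So their inner products with $a_k$ are integers $\ge-1$ with sum $-1$. We may assume that they are $-1$ and $0$ respectively. Then
$$\sigma\{\beta,\beta'\}=\{\beta+a_k,\beta'\}$$
is a splitting of $v_k$. Thus $\sigma$ maps the splittings of $v_{k-1}$ injectively to those of $v_k$. The splitting $\{a_k,v_{k-1}\}$ is not in the image, because $\sigma(a_k)=-a_k$. This completes the induction.

Distinct splittings of $v_n$ are disjoint, and each has two distinct members. By (iii), we obtain $2(n-1)$ vectors of $Y\cap\Phi$, each having inner product $1$ with $v_n$. Counting $v_n$ as well gives $|Y|\ge2n-1$.

If $\Phi$ has type $E$, it embeds in $E_8$. There exactly $56$ roots have inner product $1$ with a given root. So $n\le29$ in this case.

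**Step 5: types $A$ and $D$.** Here we can embed $\Phi$ isometrically in
$$\{f-g: f,g\in F,\ f\ne\pm g\},$$
where $F$ consists of an orthonormal set and its negatives.

We arrange the $a_i$ in a closed walk on $F$. Write $a_0=f_1-f_0$. Suppose that members with distinct indices have been written as $f_1-f_0,\dots,f_l-f_{l-1}$, and that $f_l\ne f_0$. The unused members sum to $f_0-f_l$, which has negative inner product with $f_l$. So one of them has negative inner product with $f_l$, and hence has the form $f_{l+1}-f_l$ with $f_{l+1}\in F$.

Continue until the walk returns to $f_0$. By (ii), it then uses all $n+1$ members, and $f_0,\dots,f_n$ are distinct.

For $k\ne l$, one of $\pm(f_l-f_k)$ is a subsum of $a_1,\dots,a_n$. If $f_l\ne-f_k$, then (iii) gives $f_l-f_k\in Y\cup-Y$. There are at least $(n+1)(n-1)$ such ordered pairs $(k,l)$. Each vector arises at most twice, as $f-g$ and as $(-g)-(-f)$. Hence $n^2-1\le2\,|Y\cup-Y|$. ∎

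## 5. Proof of Theorem C

### From Lie rings to groups

**Lemma 5.** *Suppose $r(1)\ne0$. Let $\mathfrak n$ be a nilpotent Lie ring of class $c$ that is free of finite rank over $\mathbb Z$. Suppose it is graded by $\overline{\mathbb Q}^\times$ with support in $X$. Then, for every sufficiently large prime $q$, some finite $q$-group of class $c$ has a fixed-point-free automorphism $\alpha$ with identity $r$. If $r=1+t+\dots+t^{p-1}$ with $p$ prime and $\mathfrak n\neq0$, then $\alpha$ has order $p$.*

*Proof.* Take a prime $q>c$ not dividing $\Delta\, r(0)r(1)$, so large that $\mathfrak n/q\mathfrak n$ has class $c$. The ring $R$ of Lemma 1 has a finite residue field $\mathbb F$ of characteristic $q$.

Let $\alpha$ act on $\mathfrak n_\lambda\otimes\mathbb F$ as multiplication by the image of $\lambda$. This is an automorphism of $\mathfrak n\otimes\mathbb F$, of order prime to $q$, with $r(\alpha)=0$. It is fixed-point-free because $q\nmid r(1)$. In the last case of the statement it has order $p$.

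By Lazard's correspondence [L], the Baker–Campbell–Hausdorff formula makes $\mathfrak n\otimes\mathbb F$ a group $G$ of exponent $q$ and class $c$. It has the same lower central factors as the Lie algebra, and $\alpha$ is an automorphism of $G$.

It remains to show that $r$ is an identity on $G$. Let $G^G$ be the group of all maps $G\to G$ under pointwise multiplication, with $\alpha$ acting by composition on the left. Let $H$ be the $\alpha$-invariant subgroup generated by the maps $\alpha^i$, $i\ge0$.

The group $G^G$ has an invariant central series whose factors are killed by $r(\alpha)$, and hence so does $H$. Thus $r(\alpha)$ is nilpotent on the $\mathbb F_q$-space $H/H'$. As $\alpha$ is semisimple there, $r(\alpha)=0$ on $H/H'$.

Write $r=\sum_i r_it^i$. We have shown that the map $w(x)=\prod_i\alpha^i(x)^{r_i}$ lies in $H'$. So it equals a product $u(x)$ of commutators of words in the $\alpha^i(x)$. The law $w(x)u(x)^{-1}=1$ has polynomial $r$, since commutators contribute zero. ∎

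### A triangular construction

The following Lie rings are analogues of Kaloujnine's iterated wreath products. The auxiliary variables $\xi$ are the usual Grassmann-envelope device. What matters here is the choice of degrees.

**Proposition 6.** *Let $k\ge1$, and let $m_0,\dots,m_k$ be positive integers. Put*
$$N=\prod_{j=0}^k(m_j+1),\qquad w=m_0+\sum_{j=1}^kj\,m_j.$$
*There is a $\mathbb Z$-graded Lie ring $\mathfrak n$, free of finite rank over $\mathbb Z$, that is nilpotent of class exactly $N$ and has support in*
$$\{-k,\dots,-1\}\cup\{1,\dots,w+1\}.$$

*Proof.* Let $\Lambda$ be the exterior algebra over $\mathbb Z$ on auxiliary generators $\xi_1,\dots,\xi_N$ of degree $0$, together with the following *variables*.

| level | number of variables | degree of each |
|---|---|---|
| $-1$ | one, called $\eta$ | $-m_0-1$ |
| $0$ | $m_0$ | $-1$ |
| $j$, for $1\le j\le k$ | $m_j$ | $j$ |

A monomial is *odd* if it has an odd number of factors, counting the $\xi$'s. For a variable $\theta$ and an odd monomial $f$, let $f\partial_\theta$ be the derivation of the associative ring $\Lambda$ that sends $\theta$ to $f$ and kills the other generators. It exists because $f$ anticommutes with every generator, and it preserves parity.

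Let $\Lambda_j$ be the subring generated by the $\xi$'s and the variables of level greater than $j$. Let $\mathfrak n$ be the additive span of all $f\partial_\theta$, where $\theta$ has some level $j$ and $f$ is an odd monomial of $\Lambda_j$.

Take two such elements $D=g\partial_{\theta'}$ and $f\partial_\theta$, with the level of $\theta'$ at least the level $j$ of $\theta$. Then $g$ does not involve $\theta$. Evaluating on generators gives
$$[D,f\partial_\theta]=D(f)\,\partial_\theta.\tag{7}$$
Here $D(f)$ is zero or, up to sign, an odd monomial of $\Lambda_j$. So $\mathfrak n$ is a Lie ring under the ordinary commutator.

*The support.* Give $f\partial_\theta$ the degree $\deg f-\deg\theta$. This grades $\mathfrak n$.

- If $\theta$ has level $j\ge1$, then either $\deg f=0$ or $j<\deg f\le w$. The degree is $-j$ or lies in $[1,w]$.
- If $\theta$ has level $0$, then $0\le\deg f\le w-m_0$. The degree lies in $[1,w]$.
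- If $\theta=\eta$, then $-m_0\le\deg f\le w-m_0$. The degree lies in $[1,w+1]$.

*The class is at most $N$.* Define a second grading, called *weight*. The $\xi$'s have weight $0$, and a variable of level $j$ has weight $\omega_j=\prod_{l>j}(m_l+1)$. Thus $\omega_k=1$ and $\omega_{-1}=N$. The product of all variables of level greater than $j$ has weight
$$\sum_{l>j}m_l\omega_l=\sum_{l>j}(\omega_{l-1}-\omega_l)=\omega_j-1.\tag{8}$$
So every spanning element of $\mathfrak n$ has weight in $[-N,-1]$, and $c(\mathfrak n)\le N$.

*The class is at least $N$.* Start with the product $f$ of all variables of level $\ge0$, multiplied by $\xi_1$ if this is needed to make it odd. By (8) it has weight $N-1$.

As long as $f$ has positive weight, do the following. Choose a variable $\theta$ of largest level $j$ occurring in $f$. Let $g$ be the product of all variables of level greater than $j$, multiplied by an unused $\xi$ if this is needed to make it odd. Then $g\partial_\theta\in\mathfrak n$. The monomials $f$ and $g$ have no common factor, so $(g\partial_\theta)(f)$ is, up to sign, a nonzero odd monomial. By (8) its weight is exactly one less than that of $f$. Replace $f$ by this monomial.

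The procedure runs for $N-1$ steps and uses at most $N$ of the $\xi$'s. By (7), each step amounts to bracketing $f\partial_\eta$ with an element of $\mathfrak n$. We obtain a nonzero commutator of length $N$. ∎

### Proof of Theorem C(1)

Suppose $w\le p-2$. Since $k\le w$, no degree in Proposition 6 is divisible by $p$. Replace each degree $n$ by $\zeta^n$, where $\zeta$ is a primitive $p$-th root of unity. Lemma 5 then gives examples of class $N$ with a fixed-point-free automorphism of order $p$.

First take $k=2$ and
$$(m_0,m_1,m_2)=\Big(\frac{p-5}2,\ \frac{p-3}2,\ 1\Big).$$
Then $w=p-2$ and $N=(p-1)(p-3)/2$. This exceeds $(p^2-1)/4$ exactly when $p>7$. For $p=11$ the parameters are $(3,4,1)$, and $N=4\cdot5\cdot2=40>30$.

Next take all $m_j=1$, so that $N=2^{k+1}$ and $w=1+k(k+1)/2$. Choose $k$ maximal with $w\le p-2$. Then $k\ge3$ and $(k+1)(k+2)\ge2p-4$. Hence $(k+2)^2\ge2p$, and $N\ge2^{\sqrt{2p}-1}$. ∎

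The construction agrees with the known values. The choice $k=1$, $(m_0,m_1)=(\frac{p-3}2,\frac{p-1}2)$ gives Higman's number $(p^2-1)/4$. For $p=7$, the choice with $k=2$ above gives $12=h(7)$.

### Proof of Theorem C(2)

Take all $m_j=1$, and choose $k\ge1$ maximal with
$$k+w+1=\tfrac12(k+1)(k+2)+1\le d.$$
Then $(k+2)(k+3)\ge2d$, so $N=2^{k+1}>2^{\sqrt{2d}-2}$.

Let $r\in\mathbb Z[t]$ be a polynomial of degree $d$ whose roots are the numbers $2^n$ with $-k\le n\le d-k$ and $n\ne0$. These roots are positive and different from $1$. A nonconstant polynomial in $t^u$ with $u\geq2$ cannot have only positive real roots. So $r$ is good and has no cyclotomic factor. Replace each degree $n$ by $2^n$ and apply Lemma 5. ∎

### Proof of Theorem C(3)

Let $\Pi$ be the weight lattice of $\Phi$, let $W$ be the Weyl group, and put $d=|\Phi|$. Write $z^\beta$, for $\beta\in\Pi$, for the basis of the group ring $\mathbb Z[\Pi]$. The invariant ring $\mathbb Z[\Pi]^W$ is a polynomial ring $\mathbb Z[y_1,\dots,y_\rho]$ [B, Ch. VI, §3.4].

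Since $W$ is transitive on $\Phi$, the polynomial
$$\prod_{\beta\in\Phi}(t-z^\beta)\in\mathbb Z[y_1,\dots,y_\rho][t]$$
is irreducible over $\mathbb Q(y_1,\dots,y_\rho)$. Its coefficient of $t^{d-1}$ is nonconstant. By Hilbert's irreducibility theorem, the integer points at which it stays irreducible are Zariski dense. Choose one at which that coefficient has absolute value greater than $d$, and let $r$ be the specialization.

The sum of the roots of $r$ has absolute value greater than $d$. As the roots are conjugate, none is a root of unity. Since $r$ is irreducible and involves both $t^d$ and $t^{d-1}$, it is good.

The ring $\mathbb Z[\Pi]$ is integral over its invariants. So the specialization extends to a homomorphism $\chi:\mathbb Z[\Pi]\to\overline{\mathbb Q}$. Then $X=\{\chi(z^\beta):\beta\in\Phi\}$, and $X=X^{-1}$.

Let $\mathfrak n$ be the integer span of the positive root vectors in a Chevalley basis of type $\Phi$. Its class is the height of the highest root, which is $\kappa-1$. Give the root vector for $\beta$ the degree $\chi(z^\beta)$ and apply Lemma 5. ∎
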